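\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Convergence in Cuts Gives Boxes in Collapsed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Limits of manifolds with Ricci curvature bounded below are rectifiable. The known uniform versions of this fact have constants which degenerate when the volume collapses.

We prove a uniform version with no assumption on volume. Outside a set of small relative measure, every unit ball is bi-Lipschitz to a definite portion of a Euclidean box, with constants depending only on the dimension and the measure discarded. The main step, following an idea of Towsner, is that magnifications converge to a Euclidean space in every cut of the nonstandard integers. We deduce that a noncollapsed manifold with nonnegative Ricci curvature has an integer order of uniform volume growth, equal to its macroscopic dimension.
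\end{abstract}

\maketitle

\section{Introduction}

Under enough magnification, every Riemannian manifold looks Euclidean. It is much less clear what one sees on the way down. A flat torus with sides $r_1\gg\cdots\gg r_n$ looks like $\R^k$ between the scales $r_{k+1}$ and $r_k$, so the apparent dimension can change several times, at arbitrary scales. Still, the torus is simple: the changes occupy boundedly many dyadic scales, and after a thin set is removed it becomes a box. We ask whether this description holds, with uniform constants, for every manifold with $\Ric\geq-(n-1)$.

Under a sectional curvature bound there is a classical result of this kind. Gromov conjectured \cite{GrW}, and Perelman proved \cite{PeW}, that the volume of a closed nonnegatively curved manifold is comparable to the product of its $n$ widths. Under a Ricci bound, Cheeger and Colding showed that each limit space is rectifiable \cite{CC1,CC3}, and Colding and Naber showed that its dimension is almost everywhere constant \cite{CN}; see \cite{MN,BS} for RCD spaces. These theorems describe the smallest scales of one space at a time.

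Uniform statements have needed more. The quantitative stratification of Cheeger and Naber \cite{ChN} assumes a lower volume bound. The uniform rectifiability theorem of Hyde, Villa and Violo \cite{HVV} assumes Ahlfors regularity, and its constants depend on the regularity constants. The usual way to count bad scales, by the drop in the logarithm of the Bishop--Gromov ratio, gives no uniform bound when the volume tends to zero. The closest result we know in the collapsed case is the rescaling theorem of Kapovitch and Wilking \cite{KW}. For a sequence converging to $\R^k$, it finds the next scale at which a compact factor appears, and they use it in a descending induction on $k$.

We settle the collapsed case using an idea of Towsner \cite{To}: a family of sequences has a uniform bound on its number of jumps exactly when, in ultraproducts, the sequences converge in every \emph{cut} of the nonstandard natural numbers. In Section \ref{sec:cuts} we show that the dyadic magnifications of a manifold converge in measure, in every cut, to a Euclidean space. In Section \ref{sec:box} we turn this into the following theorem. We write $|E|$ for Riemannian volume; manifolds are complete, connected, without boundary, and of dimension $n\geq2$.

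\begin{theorem}\label{thm:box}
There are constants $C=C(n)$ and $L=L(n,\epsilon)$ with the following property. If $M^n$ has $\Ric\geq-(n-1)$ and $p\in M$, then there are $1=r_0\geq r_1\geq\cdots\geq r_n>r_{n+1}=0$ with
\[C^{-1}r_1\cdots r_n\leq|B_1(p)|\leq Cr_1\cdots r_n,\]
and for each $\epsilon\in(0,1)$ there is a set $G\subseteq B_1(p)$ with $|G|\geq(1-\epsilon)|B_1(p)|$ such that:
\begin{itemize}
\item[(a)] $G$ has an $L$-bi-Lipschitz embedding into $[0,r_1]\times\cdots\times[0,r_n]$,
\item[(b)] for all $x\in G$ and $0<s\leq1$,
\[L^{-1}\prod_{i=1}^n\min(s,r_i)\leq|B_s(x)|\leq L\prod_{i=1}^n\min(s,r_i),\]
\item[(c)] if $x\in G$, $0\leq k\leq n$ and $Lr_{k+1}<s<r_k/L$, then $(M,d/s,x)$ is within $\epsilon$ of $\R^k$ in the pointed measured Gromov--Hausdorff distance.
\end{itemize}
\end{theorem}

The image of $G$ therefore fills a definite fraction of the box. Some set must be discarded: (b) fails near the tip of a thin smoothed cone.

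Section \ref{sec:growth} gives two applications. Gromov \cite{GrL} compared metric and volumetric notions of largeness under nonnegative sectional curvature, and asked what remains true under nonnegative Ricci curvature. Cai \cite{Cai} and Shen \cite{Sh} studied the top dimension. For noncollapsed manifolds we get an answer in every dimension.\footnote{The \emph{macroscopic dimension} of $M$ is the least $k$ for which there is a continuous map from $M$ to a $k$-dimensional simplicial complex whose fibers have uniformly bounded diameter.}

\begin{theorem}\label{thm:growth}
Suppose $M^n$ has $\Ric\geq0$ and $\inf_x|B_1(x)|>0$, and let $k$ be its macroscopic dimension. There is $c=c(M)>0$ such that
\[cR^k\leq\sup_{x\in M}|B_R(x)|\leq c^{-1}R^k\qquad\text{for all }R\geq1.\]
\end{theorem}

The second application bounds the sides of the box by the eigenvalues $\lambda_1\leq\cdots\leq\lambda_n$ of the Ricci tensor.

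\begin{theorem}\label{thm:curv}
If $M^n$ has $\Ric\geq0$, then all but an $\epsilon$ fraction of the points $x$ of any ball $B_R(p)$ satisfy
\[|B_R(p)|\leq\frac{L(n,\epsilon)\,R^n}{(1+R^2\lambda_n(x))\prod_{k=1}^{n-2}(1+R^2\lambda_k(x))^{1/2}}.\]
\end{theorem}

In particular, scalar curvature at least $1$ gives $|B_R(p)|\leq C(n)R^{n-2}$, as conjectured in \cite{GrL}. See \cite{CLS} for dimension three, and \cite{WXZZ,CM} for related drops in dimension. We recall, but could not verify, that heat kernel proofs of this conjecture and of the gap between growth orders $n$ and $n-1$ were announced in 2026, and that the $(n-1)$-form used in Lemma \ref{lem:chart} appears in that work. We claim no priority for those special cases.

\section{Cuts and Magnifications}

\subsection{Ultraproducts}

Fix a nonprincipal ultrafilter $\mathcal U$ on $\N=\{0,1,\ldots\}$. Let $\N^*$ be the ordered set of sequences $\bar j=[j_i]$ of natural numbers, modulo $\mathcal U$.

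\begin{definition}
A \emph{cut} is a nonempty initial segment $I\subseteq\N^*$ closed under successor. A property holds \emph{eventually in $I$} if it holds for all sufficiently large $\bar j\in I$. Given uniformly bounded real sequences $(b^i_j)_{j\in\N}$, we put $b_{\bar j}=\lim_{\mathcal U}b^i_{j_i}$.
\end{definition}

We need Towsner's criterion only when the limit is zero. The proof is his.

\begin{lemma}[\cite{To}]\label{lem:towsner}
Let $\mathcal C$ be a uniformly bounded family of nonnegative sequences. Suppose that for all $b^0,b^1,\ldots\in\mathcal C$, the extension $b_{\bar j}$ tends to $0$ in every cut. Then for each $\delta>0$ there is a $K$ such that every $b\in\mathcal C$ has at most $K$ terms $b_j\geq\delta$.
\end{lemma}
\begin{proof}
Otherwise choose $b^i\in\mathcal C$ which is at least $\delta$ at indices $j^i_1<\cdots<j^i_i$. For each $l\geq1$ let $\bar j_l=[j^i_l]$. These increase strictly, so $I=\{\bar j\mid\bar j\leq\bar j_l\text{ for some }l\}$ is a cut. They are cofinal in $I$ and $b_{\bar j_l}\geq\delta$, a contradiction.
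\end{proof}

\subsection{Ricci Limits}

From now on $M^n$ has $\Ric\geq-(n-1)$, $\Omega=B_1(p)$, and $\mu$ is volume on $\Omega$ normalized to have mass $1$. The letter $C$ and the relation $\asymp$ involve constants depending only on $n$. Other constants may depend on $n$ and on the named parameters, but never on $(M,p)$ unless we say so.

The Bishop--Gromov inequality gives doubling and the weak type maximal inequality at bounded scales. It also gives $|B_{(1+\eta)r}(x)|\leq(1+C\eta)|B_r(x)|$ for $r,\eta\leq1$. If $E\subseteq\Omega$ and $r\leq1$, a maximal $r/2$-separated set $Z\subseteq E$ satisfies
\begin{equation}\label{eq:cover}
E\subseteq\bigcup_{z\in Z}B_{r/2}(z),\qquad\sum_{z\in Z}|B_r(z)|\leq C_1|\Omega|,\qquad C_1=C_1(n).
\end{equation}

Let $\mathcal X$ be the closure, in the pointed measured Gromov--Hausdorff topology, of the set of all such pointed manifolds, with the measure normalized on the unit ball. It is compact and metrizable, and we fix a metric $D\leq1$ on it. If $(X,d,\nu)$ underlies a member of $\mathcal X$, $x\in X$ and $0<r\leq1$, the \emph{magnification}
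\[V(x,r)=\bigl(X,\ d/r,\ \nu/\nu(B_r(x)),\ x\bigr)\]
belongs to $\mathcal X$. Spheres have measure zero, so $V(x,r)$ and $\nu(B_r(x))$ are jointly continuous in the space, the point and the radius.

\begin{definition}
Let $\mathcal S_k\subseteq\mathcal X$ be the closed set of spaces which are limits of manifolds with $\Ric\geq-o(1)$ and are isometric to some product $\R^k\times Y$. For $0\leq k\leq n$, put
\begin{gather*}
e_k(x,r)=D(V(x,r),\R^k),\qquad\pi_k(x,r)=D(V(x,r),\mathcal S_k),\\
\pi_k^*(x,r)=\sup_{t\leq r}\pi_k(x,t).
\end{gather*}
The set $\mathcal S_{n+1}$ is empty, and we put $\pi_{n+1}=\pi^*_{n+1}=1$.
\end{definition}

Note that $\pi_k\leq e_l$ when $k\leq l$. By compactness, $\pi_0^*(x,r)\to0$ as $r\to0$, uniformly in $M$ and $x$. For a map $u=(u_1,\ldots,u_k)$, let $A_u$ be the matrix $(\langle\nabla u_a,\nabla u_b\rangle)_{a,b}$. We use the following published results.

\begin{itemize}
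\item[(R1)] \cite[\S\S1--2]{CC1} On a member $\R^k\times Y$ of $\mathcal S_k$, the measure is the product of Lebesgue measure and a measure on $Y$. In any member of $\mathcal X$, at almost every point, every tangent cone is Euclidean.

\item[(R2)] \cite{CC0}; see also \cite[\S4]{CJN}. Suppose $(M_i,x_i)\to X$ and $\Ric_{M_i}\geq-o(1)$. If $X\in\mathcal S_k$, then for each $R$ there are harmonic maps $u_i:B_R(x_i)\to\R^k$ with
\begin{equation}\label{eq:split}
|\nabla u_i|\leq C,\qquad\frac1{|B_R(x_i)|}\int_{B_R(x_i)}|A_{u_i}-\mathrm{Id}|\to0.
\end{equation}
Conversely, suppose $u_i$ are harmonic on balls $B_{R_i}(x_i)$ with $R_i\to\infty$, vanish at $x_i$, and satisfy \eqref{eq:split} for each $R$. Then $X=\R^k\times Y$, and a subsequence of the $u_i$ converges locally uniformly to the projection onto $\R^k$.\footnote{The Hessian condition usually included here follows from \eqref{eq:split}, Bochner's formula and the cutoff functions of \cite{CC0}.}

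\item[(R3)] \cite[\S3]{CN} If $\gamma:[0,1]\to M$ is a minimizing geodesic of length at most $2$, and $a,b\in[\tau,1-\tau]$ with $\tau>0$, then $|B_s(\gamma(a))|\leq C(n,\tau)|B_s(\gamma(b))|$ for all $s\leq1$.\footnote{It is proved there for geodesics of unit length and small $s$. Rescale shorter geodesics, cover longer ones by overlapping unit segments, and use doubling for the remaining $s$.}
\end{itemize}

\section{Comparing Different Points}

We first use (R3) to show that two substantial parts of $\Omega$ cannot have different dimensions at the same scale.

\begin{lemma}\label{lem:typical}
For each $\epsilon>0$ there is a $\Lambda$, and in every $\Omega$ a Borel set $T_\epsilon$ with $\mu(T_\epsilon)\geq1-\epsilon$, such that $|B_s(x)|\leq\Lambda|B_s(y)|$ for all $x,y\in T_\epsilon$ and $s\leq1$.
\end{lemma}
\begin{proof}
Fix a small $\tau>0$. For $y$ outside the cut locus of $x$, let $c_x(y)$ be the point of the minimizing geodesic from $x$ to $y$ at distance $(1-\tau)d(x,y)$ from $x$. The map $c_x$ is injective, and by Bishop's comparison its Jacobian is at least $1-C\tau$ on $B_2(x)$.

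Apply to $\Omega\times\Omega$ first $(x,y)\mapsto(x,c_x(y))$ and then $(x,y)\mapsto(c_y(x),y)$. The image has volume at least $(1-C\tau)|\Omega|^2$. It lies in $B_{1+2\tau}(p)^2$, which has volume at most $(1+C\tau)|\Omega|^2$. So it contains all but a $C\tau$ fraction of $\Omega\times\Omega$.

Each pair in the image is $(\gamma(\tau(1-\tau)),\gamma(1-\tau))$ for a geodesic as in (R3), so its two points have comparable ball volumes at every radius $s\leq1$. Take $C\tau<\epsilon$. By Fubini, some point is comparable in this sense to all points of a set of measure at least $1-\epsilon$. Let $T_\epsilon$ be that set.
\end{proof}

\begin{lemma}\label{lem:dichotomy}
For each $\gamma>0$ there is a $\delta\in(0,\gamma]$ such that, for $r\leq1$ and $0\leq k\leq n$, the sets $\{e_k(\cdot,r)<\delta\}$ and $\{\pi_{k+1}(\cdot,r)<\delta\}$ do not both have $\mu$-measure greater than $\gamma$.
\end{lemma}
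\begin{proof}
Let $\Lambda$ be the constant for $T_\gamma$, and choose $t\leq1/2$ with $t^k>\Lambda^2(2t)^{k+1}$ for all $k\leq n$. The ratio $q(x)=|B_{tr}(x)|/|B_r(x)|$ is a uniformly continuous function of $V(x,r)$. It equals $t^k$ at $\R^k$. On $\mathcal S_{k+1}$ it is at most $(2t)^{k+1}$, because the measure is a product and the unit ball contains the product of the balls of radius $1/2$.

Thus, for small $\delta$, we have $q(x)>\Lambda^2q(y)$ whenever $x$ is in the first set and $y$ is in the second. So the two sets cannot both meet $T_\gamma$.
\end{proof}

\section{Euclidean Limits in Every Cut}\label{sec:cuts}

\subsection{Preliminaries}

The next lemma collects what we need about harmonic charts. The maximal function argument is due to Cheeger and Colding \cite{CC3} (see also \cite{KW,BPS}), and the integration by parts behind (iii) is of the kind used in \cite{CCT}. What matters here is that no constant depends on the ratio $r/s$.

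\begin{lemma}\label{lem:chart}
For each $\epsilon>0$ there is a $\delta>0$ with the following property. If $0\leq k\leq n$, $r\leq\delta$ and $\pi_k(z,r)<\delta$, then there are a $C$-Lipschitz map $u:B_{3r}(z)\to\R^k$ and a Borel set $H\subseteq B_r(z)$ with $|H|\geq(1-\epsilon)|B_r(z)|$ such that:
\begin{itemize}
\item[(i)] $\pi_k^*(x,r)<\epsilon$ for all $x\in H$;
\item[(ii)] if $x\in H$, $s\leq r$ and $e_k(x,s)<\delta$, then $e_k(x,t)<\epsilon$ for $s\leq t\leq r$, and
\[|u(x)-u(y)|\geq d(x,y)/2\quad\text{whenever }s\leq d(x,y)\leq2r;\]
\item[(iii)] if $k\geq1$ and a Borel set $E\subseteq H$ is covered by $N$ balls of radius $s$, then $N\geq C^{-1}(|E|/|B_r(z)|)^k(r/s)^k$;
\item[(iv)] if $k\geq1$, then $\int_H(n+\lambda_k)\leq Cr^{-2}|B_r(z)|$, and if $k=n-1$ the same holds with $\lambda_n$ in place of $\lambda_k$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix $k$ and take any sequence of examples satisfying the hypotheses with $\delta_i\to0$. It suffices to prove the conclusions along a subsequence. Rescale so that the balls have radius $1$, and assume they converge to a member of $\mathcal S_k$.

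By (R2) and a diagonal argument, there are $R_i\to\infty$, $\theta_i\to0$ and harmonic maps $u_i:B_{3R_i}(z_i)\to\R^k$ with
\[|\nabla u_i|\leq C,\qquad\int_{B_{3R_i}(z_i)}|A_{u_i}-\mathrm{Id}|\leq\theta_i^2|B_1(z_i)|.\]
We take $R_i\leq1/\delta_i$, so doubling is uniform at these scales. Let $H_i$ consist of those $x\in B_1(z_i)$ for which the average of $|A_{u_i}-\mathrm{Id}|$ on $B_\rho(x)$ is at most $\theta_i$ for every $\rho\leq R_i$. The maximal inequality gives $|H_i|\geq(1-C\theta_i)|B_1(z_i)|$.

By the converse in (R2), for any $x_i\in H_i$ and $t_i\leq2$, a subsequence of $V(x_i,t_i)$ converges to some $\R^k\times Y\in\mathcal S_k$, and $(u_i-u_i(x_i))/t_i$ converges to the projection. This proves (i).

\begin{claim}
If $x_i\in H_i$, $s_i\leq1$ and $e_k(x_i,s_i)\to0$, then $\sup_{s_i\leq t\leq2}e_k(x_i,t)\to0$.
\end{claim}
\begin{proof}
The members $\R^k\times Y'$ of $\mathcal S_k$ with $Y'$ unbounded form a closed set not containing $\R^k$. So they are at distance at least some $\beta_0>0$ from it.

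If the claim fails, there is a $\beta\in(0,\beta_0)$ and, along a subsequence, a least $t_i\in[s_i,2]$ with $e_k(x_i,t_i)=\beta$. We may assume $V(x_i,t_i)\to X=\R^k\times Y$ and $s_i/t_i\to a$. Since $D(X,\R^k)=\beta$, the geodesic space $Y$ is not a point.

If $a>0$, the magnification of $X$ at radius $a$ is $\R^k$, which is impossible. If $a=0$, every magnification of $X$ at its base point is within $\beta$ of $\R^k$, and hence so is every tangent cone there. But these tangent cones have the form $\R^k\times Y'$ with $Y'$ unbounded, contradicting $\beta<\beta_0$.
\end{proof}

This gives the first part of (ii). For the second, take $t_i=d(x_i,y_i)\in[s_i,2]$. By the claim the limiting factor $Y$ is a point, so $|u_i(x_i)-u_i(y_i)|/t_i\to1$.

For the rest, fix a large $i$ and drop it from the notation. Let $m$ be volume divided by $|B_1(z)|$. Integrating Bochner's formula against the square of a cutoff gives $\int_{B_2(z)}|\nabla^2u|^2\,dm\leq C$. Let $0\leq\phi\leq1$ be smooth, supported in $B_2(z)$ and equal to $1$ on $B_1(z)$, with $|\nabla\phi|\leq C$. By continuity, $|A_u-\mathrm{Id}|\leq\theta$ at each point of $H$.

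\begin{claim}
The measure $J=u_*(\phi\det A_u\,m)$ satisfies $J(S)\leq C\mathcal L^k(S)^{1/k}$ for all Borel $S\subseteq\R^k$, where $\mathcal L^k$ is Lebesgue measure.
\end{claim}
\begin{proof}
Put $Z_a=\phi\sum_b(\operatorname{adj}A_u)_{ab}\nabla u_b$. The gradient and Hessian bounds give $\int|\dv Z_a|\,dm\leq C$. For a test function $f$ on $\R^k$,
\[\int\partial_af\,dJ=\int\langle Z_a,\nabla(f\circ u)\rangle\,dm=-\int(f\circ u)\dv Z_a\,dm.\]
So $J$ has a compactly supported density of total variation at most $C$. By the Sobolev inequality, this density has norm at most $C$ in $L^{k/(k-1)}$, meaning $L^\infty$ if $k=1$. Now apply H\"older's inequality.
\end{proof}

In (iii), $u(E)$ lies in a union $S$ of $N$ balls of radius $Cs$, and $\det A_u\geq1/2$ on $E$. Hence $m(E)\leq2J(S)\leq C(Ns^k)^{1/k}$, as required.

For (iv), recall that a compactly supported vector field $W$ satisfies
\[\int\Ric(W,W)=\int\bigl((\dv W)^2-\operatorname{tr}(\nabla W\circ\nabla W)\bigr)\leq C\int|\nabla W|^2.\]
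This comes from integrating $\dv(\nabla_WW-W\dv W)$, so it also holds when $W$ is only defined locally up to sign. Apply it to $W_a=\phi\nabla u_a$ for $a\leq k$. If $k=n-1$, apply it also to the field $W_n$ dual to $\phi\,{*}(du_1\wedge\cdots\wedge du_{n-1})$.

In the rescaled metric $g$, the form $Q=\Ric+nr^2g$ is positive, with eigenvalues $r^2(n+\lambda_a)$. We have shown that $\int Q(W_a,W_a)\,dm\leq C$. On $H$ the fields $W_a$ are almost orthonormal, so the min-max principle gives $r^2(n+\lambda_k)\leq2\sum_{a\leq k}Q(W_a,W_a)$ there. When $k=n-1$, using all $n$ fields gives the same bound for $\lambda_n$.
\end{proof}

Applying (i) to the balls in \eqref{eq:cover}, we see that splitting persists. For each $\epsilon>0$ there is a $\delta>0$ such that
\begin{equation}\label{eq:persist}
\mu\{\pi_k(\cdot,r)<\delta,\ \pi_k^*(\cdot,r)\geq\epsilon\}<\epsilon\qquad\text{for all }r\leq\delta.
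\end{equation}
Next, a product which is not yet Euclidean gains a line within boundedly many scales.

\begin{lemma}\label{lem:gain}
For all $\epsilon,\delta\in(0,1)$ there are $\theta\in(0,\delta]$ and $m\in\N$ such that, for $r\leq\theta$ and $0\leq k\leq n$,
\[\mu\{\pi_k(\cdot,r)<\theta,\ e_k(\cdot,r)\geq\epsilon,\ \pi_{k+1}^*(\cdot,2^{-m}r)\geq\delta\}\leq\delta.\]
\end{lemma}
\begin{proof}
Put $\delta'=\delta/C_1$. By \eqref{eq:cover}, it suffices to show the following: if $\pi_k(z,r)<\theta$ and $e_k(z,r)\geq\epsilon$, then $\pi^*_{k+1}(\cdot,2^{-m}r)<\delta$ on all but a $\delta'$ fraction of $B_r(z)$.

Suppose this fails for $\theta=1/i$ and $m=i$, for arbitrarily large $i$ and a fixed $k$. Rescale the offending balls to radius $1$ and pass to a limit $(X,\nu)$. Then $X=\R^k\times Y$ with $Y$ not a point. Every tangent cone of $X$ is $\R^k\times Y'$ with $Y'$ unbounded, so a Euclidean tangent cone has dimension greater than $k$. By (R1), $\pi_{k+1}(y,t)\to0$ as $t\to0$ for almost every $y\in X$. (If $k=n$, this is already a contradiction.)

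Let $\delta_1$ be the constant in \eqref{eq:persist} for the tolerance $\delta'/2$. Choose $t\leq\delta_1$ so that the closed set $\{y\in\bar B_1\mid\pi_{k+1}(y,t)\geq\delta_1\}$ has $\nu$-measure less than $\delta'/2$. By joint continuity of magnifications, the same holds in the rescaled manifolds for large $i$. Applying \eqref{eq:persist} there, $\pi^*_{k+1}(\cdot,t)<\delta$ outside a $\delta'$ fraction of the unit ball. This is a contradiction once $2^{-i}\leq t$.
\end{proof}

\subsection{Convergence}

Take any sequence $(M_i,p_i)$. For $\bar j=[j_i]$ we abbreviate
\[\mu\{e_k(\bar j)\geq\epsilon\}=\lim_{\mathcal U}\mu_i\{x\mid e_k(x,2^{-j_i})\geq\epsilon\},\]
and similarly for other conditions.

\begin{theorem}\label{thm:cut}
For every cut $I$ there is a $k\in\{0,\ldots,n\}$ such that, for each $\epsilon>0$, $\mu\{e_k(\bar j)\geq\epsilon\}$ tends to $0$ in $I$.
\end{theorem}
\begin{proof}
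Say that $k$ \emph{splits} if, for each $\theta>0$, eventually $\mu\{\pi_k^*(\bar j)\geq\theta\}\leq\theta$. Since $I\supseteq\N$, the number $0$ splits, while $n+1$ does not. Let $k$ be the largest number which splits. As $\pi^*_{k+1}(\bar j)$ decreases with $\bar j$, there is a $\beta>0$ with
\begin{equation}\label{eq:beta}
\mu\{\pi^*_{k+1}(\bar j)\geq\beta\}\geq\beta\qquad\text{for every }\bar j\in I.
\end{equation}
Because $k$ splits, Lemma \ref{lem:gain} gives, for all $\epsilon,\delta\in(0,1)$, an $m\in\N$ such that eventually
\begin{equation}\label{eq:gain}
\mu\{e_k(\bar j)\geq\epsilon,\ \pi^*_{k+1}(\bar j+m)\geq\delta\}\leq2\delta.
\end{equation}

Since $I$ is a cut, $\bar j+m\in I$, however large $m$ is. So we may compare \eqref{eq:gain}, for $\delta=\beta/4$, with \eqref{eq:beta} at $\bar j+m$. We find that for every $\epsilon>0$, eventually $\mu\{e_k(\bar j)<\epsilon\}\geq\beta/2$.

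Now let $0<\gamma<\beta/2$, and take $\delta\leq\gamma$ from Lemma \ref{lem:dichotomy}. Eventually $\mu\{e_k(\bar j)<\delta\}>\gamma$, so eventually
\[\mu\{\pi^*_{k+1}(\bar j)<\delta\}\leq\mu\{\pi_{k+1}(\bar j)<\delta\}\leq\gamma.\]
Using this at $\bar j+m$ together with \eqref{eq:gain}, eventually $\mu\{e_k(\bar j)\geq\epsilon\}\leq3\gamma$. Since $\gamma$ was arbitrary, we are done.
\end{proof}

\begin{definition}
An index $j\in\N$ is \emph{$\delta$-flat of dimension $k$} for $(M,p)$ if $2^{-j}\leq\delta$ and $\mu\{e_k(\cdot,2^{-j})\geq\delta\}<\delta$.
\end{definition}

By Theorem \ref{thm:cut}, the sequences $b_j=2^{-j}+\min_k\int e_k(x,2^{-j})\,d\mu(x)$ satisfy the hypothesis of Lemma \ref{lem:towsner}. An index with $b_j<\delta^2$ is $\delta$-flat, so we have:

\begin{theorem}\label{thm:flat}
For each $\delta\in(0,1)$ there is a $K=K(n,\delta)$ such that, for every $(M,p)$, all but at most $K$ indices are $\delta$-flat.
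\end{theorem}

\section{The Box}\label{sec:box}

\subsection{Side Lengths}

\begin{lemma}\label{lem:stretch}
There is a $\delta_0=\delta_0(n)>0$ with the following property. Fix $x_0\in T_{1/4}$ and put $v(s)=|B_s(x_0)|$. If $a\leq b$ are $\delta_0$-flat of dimensions $k$ and $l$, then $k\leq l$. If $k=l$, then $v(2^{-a})/v(2^{-b})\asymp2^{k(b-a)}$.
\end{lemma}
\begin{proof}
Write $r=2^{-a}$ and $s=2^{-b}$. Let $c>0$ be the least of the distances $D(\R^{l'},\mathcal S_{k'})$ for $l'<k'\leq n$. If $\delta_0$ is small, \eqref{eq:persist} gives a point $x$ with $\pi_k^*(x,r)<c/2$ and $e_l(x,s)<c/2$. Hence $k\leq l$.

Suppose $k=l$. The set
\[E_0=T_{1/4}\cap\{e_k(\cdot,r)<\delta_0\}\cap\{e_k(\cdot,s)<\delta_0\}\]
has measure at least $1/2$. By \eqref{eq:cover}, some $z\in E_0$ has $|E_0\cap B_r(z)|\geq|B_r(z)|/(2C_1)$. Apply Lemma \ref{lem:chart} at $z$ with $\epsilon=1/(4C_1)$, which is allowed if $\delta_0$ is small. Then $E=E_0\cap H$ has $|E|\asymp|B_r(z)|\asymp v(r)$.

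Let $N$ be the size of a maximal $s$-separated subset of $E$. The $s$-balls about its points cover $E$, and the $s/2$-balls are disjoint and lie in $B_{2r}(z)$. All these balls have volume $\asymp v(s)$, so $Nv(s)\asymp v(r)$.

By (ii), $u$ maps these points to an $s/2$-separated subset of a ball of radius $Cr$ in $\R^k$, so $N\leq C(r/s)^k$. By (iii), or trivially if $k=0$, we have $N\geq C^{-1}(r/s)^k$.
\end{proof}

In particular the dimension of a $\delta_0$-flat index is unique. Since $M$ is smooth, all sufficiently large indices are $\delta_0$-flat of dimension $n$.

\begin{definition}
For $1\leq k\leq n$, let $j_k$ be the least $\delta_0$-flat index of dimension at least $k$. Put $j_0=0$, $j_{n+1}=\infty$, and
\[r_k=2^{-j_k},\qquad P(s)=\prod_{i=1}^n\min(s,r_i).\]
\end{definition}

For $\delta\leq\delta_0$, a $\delta$-flat index $j$ has dimension $k$ exactly when $j_k\leq j<j_{k+1}$.

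\begin{lemma}\label{lem:profile}
For $0<s\leq1$ we have $v(s)\asymp P(s)$. In particular, $|\Omega|\asymp r_1\cdots r_n$.
\end{lemma}
\begin{proof}
The $\delta_0$-flat indices fall into at most $n+1$ successive classes, by dimension. On $[r_{k+1},r_k]$, $P$ is a constant multiple of $s^k$. So Lemma \ref{lem:stretch} shows that $v/P$ varies by a bounded factor over the radii in one class.

Let $K_0=K(n,\delta_0)$. By Theorem \ref{thm:flat}, successive flat indices differ by at most $K_0+1$, and each $s\leq1$ is within a factor $2^{K_0+1}$ of a flat radius. Both $v$ and $P$ are doubling, so $v/P$ varies by a bounded factor on all of $(0,1]$. As $s\to0$, it tends to the volume of the Euclidean unit ball. Finally, $|\Omega|\asymp v(1)$ by doubling.
\end{proof}

\subsection{The Embedding}

\begin{proof}[Proof of Theorem \ref{thm:box}]
Let $\eta$ be $\epsilon$ divided by a large dimensional constant. Take $\delta\leq\min(\delta_0,\eta)$ from Lemma \ref{lem:chart} for the tolerance $\eta$. Put $K=K(n,\delta)$ and $\Gamma=2^{K+2}/\eta$. In this proof, ``bounded'' and ``comparable'' allow dependence on $n$ and $\epsilon$. We obtain $G$ from $\Omega$ by three removals, each of measure at most $C\eta$.

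First, remove the complement of $T_\eta$. Since $T_\eta$ meets $T_{1/4}$, Lemma \ref{lem:profile} gives (b).

Second, call $k\in\{0,\ldots,n\}$ \emph{long} if $\Gamma r_{k+1}<r_k/\Gamma$; thus $n$ is long. For each long $k$, choose $\delta$-flat indices
\[a_k\in[j_k,j_k+K],\qquad b_k\in[j_{k+1}-K-1,j_{k+1}-1],\]
omitting $b_n$. They have dimension $k$. Remove the points at which $e_k(\cdot,2^{-a_k})\geq\delta$ or $e_k(\cdot,2^{-b_k})\geq\delta$. Cover what remains as in \eqref{eq:cover}, with $r=2^{-a_k}$. Lemma \ref{lem:chart} gives $u_z$ and $H_z$ for each center $z$, and we remove all the sets $B_r(z)\setminus H_z$.

Part (ii) of that lemma now applies at every remaining point with $s=2^{-b_k}$. When $k=n$ it applies with arbitrarily small $s$, by smoothness. This proves (c) for any $L\geq\Gamma$. Moreover, any set of remaining points of diameter at most $r_k/\Gamma\leq r/2$ lies in a single $H_z$.

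Third, call the intervals $[r_k/\Gamma,\Gamma r_k]$, $0\leq k\leq n$, \emph{windows}. List $2$, $0$ and the endpoints of windows less than $2$ as
\[2=\rho_0>\rho_1>\cdots>\rho_T>\rho_{T+1}=0,\qquad T\leq2n+2.\]
Each interval $[\rho_{t+1},\rho_t]$ either lies in a window or equals $[\Gamma r_{k+1},r_k/\Gamma]$ for a long $k$.

For $1\leq t\leq T$, order a maximal $\rho_t/4$-separated subset of $\Omega$. Assign each point of $\Omega$ to the first center $z$ whose ball $B_{\rho_t/4}(z)$ contains it. Remove the annuli $B_{\rho_t/4+\eta\rho_t}(z)\setminus B_{\rho_t/4}(z)$, which have total measure at most $C\eta$. Remaining points assigned to different centers are at least $\eta\rho_t$ apart. This completes the definition of $G$.

Let $\mathcal P_t$ be the partition of $G$ by the first $t$ assignments, with $\mathcal P_0=\{G\}$, and let $\mathcal P_{T+1}$ be the partition into points. Cells of $\mathcal P_t$ have diameter at most $\rho_t$ and mutual distances at least $\eta\rho_t$. Choose a representative in every cell. For $Q\in\mathcal P_t$ with $t\leq T$, let $Q'$ be the set of representatives of the cells of $\mathcal P_{t+1}$ inside $Q$.

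\begin{claim}
There is a bounded $L_1$ such that each $Q'$ has an $L_1$-bi-Lipschitz map $f_Q:Q'\to\R^n$ with $|f_Q|\leq L_1\rho_t$. It takes values in the first coordinate axis if $[\rho_{t+1},\rho_t]$ lies in a window, and in $\R^k\times\{0\}$ if this interval is $[\Gamma r_{k+1},r_k/\Gamma]$.
\end{claim}
\begin{proof}
In the first case, distances in $Q'$ lie between $\eta\Gamma^{-2}\rho_t$ and $\rho_t$. By doubling, $Q'$ has boundedly many points, and we send them to successive multiples of $\rho_t$.

In the second case, $Q$ lies in one $H_z$, and distances in $Q'$ are at least $\eta\Gamma r_{k+1}$. For $k<n$ this is at least $2^{-b_k}$. By (ii), we may take $f_Q$ to be a translate of $u_z$.
\end{proof}

Write $Q_t(x)$ for the cell of $\mathcal P_t$ containing $x$, and $x_t$ for its representative. For a small $\kappa\in(0,1/2)$, define
\[F(x)=\sum_{t=0}^T\kappa^tf_{Q_t(x)}(x_{t+1}).\]
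Given $x\neq y$, let $t$ be largest with $Q_t(x)=Q_t(y)$. The terms before $t$ cancel in $F(x)-F(y)$. The distances $d(x,y)$ and $d(x_{t+1},y_{t+1})$ are both at least $\eta\rho_{t+1}$ and differ by at most $2\rho_{t+1}$. So they are comparable, and term $t$ has size comparable to $\kappa^td(x,y)$, with constants independent of $\kappa$. The later terms contribute at most
\[4L_1\kappa^{t+1}\rho_{t+1}\leq4L_1\eta^{-1}\kappa^{t+1}d(x,y).\]
For $\kappa=\kappa(n,\epsilon)$ small enough, $F$ is therefore bi-Lipschitz with a bounded constant.

For $i\geq2$, only the intervals belonging to long $k\geq i$ contribute to the $i$-th coordinate of $F$, so that coordinate is at most a bounded multiple of $r_i$. For the first coordinate, it suffices to bound the diameter of $G$ by a bounded multiple of $r_1$. If $0$ is not long, then $r_1\geq\Gamma^{-2}$ and this is clear. If $0$ is long, (ii) with $k=0$ says that no point of $M$ is at distance $2^{-b_0}$ from a point of $G$. Since $M$ is connected, its diameter is at most $2^{1-b_0}\leq\Gamma r_1$.

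Translating $F$ and dividing by a bounded constant gives (a).
\end{proof}

The conclusion passes to Ricci limit spaces. Take the sets $G$ compact, and pass to a subsequence along which the side lengths, the sets and the embeddings converge. The sides tending to zero disappear. We obtain an $L$-bi-Lipschitz embedding of all but an $\epsilon$ fraction of the limiting unit ball into a box of some dimension $k$. On that set, the limit measure of $B_s(x)$ is comparable to $\prod_{i\leq k}\min(1,s/r_i)$.

\section{Volume Growth at Large Scales}\label{sec:growth}

When $\Ric\geq0$, we can rescale any ball $B_R(p)$ to a unit ball. We write $r_k(p,R)$ for the resulting side lengths in the original units, so $r_0(p,R)=R$.

\begin{proof}[Proof of Theorem \ref{thm:curv}]
Rescale so that $R=1$, and choose $\eta,\delta,K$ as in the last proof. For $1\leq k\leq n-1$, take a $\delta$-flat index $j\in[j_k,j_k+K]$ and put $r=2^{-j}\geq2^{-K}r_k$. Its dimension is at least $k$, so $\pi_k(\cdot,r)<\delta$ outside a set of measure $\delta$.

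Apply Lemma \ref{lem:chart}(iv) to a cover as in \eqref{eq:cover}, and then use Chebyshev's inequality. Outside a set of measure $C\eta$ we obtain
\[n+\lambda_k\leq L_2r_k^{-2}\quad(1\leq k\leq n-1),\qquad n+\lambda_n\leq L_2r_{n-1}^{-2},\]
where $L_2=C4^K/\eta$. Substitute these into $|B_1(p)|\leq Cr_1\cdots r_{n-2}\,r_{n-1}^2$.
\end{proof}

To identify the exponent in Theorem \ref{thm:growth}, we need two more published results.
\begin{itemize}
\item[(R4)] \cite{LLNR,Pa} For each $k$ there is a $c_k>0$ with the following property. Suppose that, for some $R$, every $R$-ball in a proper metric space can be covered by balls whose radii satisfy $\sum s_i^{k+1}\leq c_kR^{k+1}$. Then the space has macroscopic dimension at most $k$.
\item[(R5)] \cite[Appendix 1]{CC1}; see also \cite{PeV}. There is an $\epsilon_n>0$ with the following property. If $\Ric\geq0$ and $B_t(x)$ is within Gromov--Hausdorff distance $\epsilon_nt$ of the $t$-ball in $\R^n$, then $B_s(x)$ is contractible in $B_{Cs}(x)$ for all $s\leq t/C$.
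\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Let $v_0=\inf_x|B_1(x)|$. Let $k$ be the largest index for which $r_k(p,R)$ is unbounded as $p$ and $R$ vary. We prove the volume bounds for this $k$, and then show that it is the macroscopic dimension.

The first $k$ sides are at most $R$, and the others are bounded in terms of $M$. So $|B_R(p)|\leq C(M)R^k$. Conversely, given $R\geq1$, choose a ball whose sides satisfy $r_k\geq R$. By Lemma \ref{lem:profile}, its point $x_0$ satisfies
\[|B_R(x_0)|\asymp R^k\prod_{i>k}\min(R,r_i)\geq R^k\prod_{i=1}^n\min(1,r_i)\asymp R^k|B_1(x_0)|\geq v_0R^k.\]

The upper bound and $v_0>0$ show that every ball of radius $R\geq1$ is covered by $C(M)R^k$ balls of radius $2$. Taking $R$ large in (R4), the macroscopic dimension is at most $k$.

For the reverse inequality, assume $k\geq1$. Given $\epsilon>0$, take $\delta\leq\delta_0$ from Lemma \ref{lem:chart}, put $K=K(n,\delta)$, and choose a ball with $r_k\geq2^K$. It has a $\delta$-flat index of dimension at least $k$ whose radius, in the original units, is at least $1$. By (i), there is an $x$ with $\pi_k(x,1)<\epsilon$. Hence some sequence $(M,x_i)$ converges to a product $\R^k\times Y$.

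Since $v_0>0$, this limit is locally Ahlfors $n$-regular, so its Euclidean tangent cones have dimension $n$. By (R1) and translation invariance, there are $y\in Y$ and $t>0$ such that every ball $B_t((a,y))$, $a\in\R^k$, is within $\epsilon_nt/2$ of the $t$-ball in $\R^n$.

Fix $\rho>1$ and triangulate $[0,\rho]^k$ with mesh $h$ much smaller than $\min(t,1)$. For large $i$, send each vertex $a$ to a point of $M$ corresponding to $(a,y)$ under an $h$-approximation. By (R5), this extends one skeleton at a time to a continuous map $\sigma:[0,\rho]^k\to M$ taking each simplex to a set of diameter at most $Ch$. Thus $d(\sigma(a),\sigma(b))\geq|a-b|-1$.

Let $f$ be a continuous map from $M$ to a complex of dimension less than $k$. By Lebesgue's covering theorem, some fiber of $f\circ\sigma$ meets two opposite faces of the cube. So $f$ has a fiber of diameter at least $\rho-1$. Since $\rho$ was arbitrary, the macroscopic dimension is at least $k$.
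\end{proof}

The assumption $v_0>0$ is needed even for the exponent to be an integer. Consider the following metric on $\R^9\times S^1$, of the type studied in \cite{Wei}:
\[dt^2+f(t)^2g_{S^8}+h(t)^2d\theta^2,\qquad f=t(1+t^2)^{-1/4},\quad h=(1+t^2)^{-1/8}.\]
Here
\[-\frac{8f''}f=\frac{12+2t^2}{(1+t^2)^2},\quad-\frac{8f'h'}{fh}=\frac{2+t^2}{(1+t^2)^2},\quad\frac{h''}h=\frac{5t^2-4}{16(1+t^2)^2}.\]
The first two quantities exceed the third, so the Ricci curvature is positive in the radial and circle directions. It is positive along the sphere because $f''<0$, $0<f'\leq1$ and $h'\leq0$. A ball of radius $R\geq1$ centered at $t\geq2R$ has volume comparable to $R\min(R,t^{1/2})^8t^{-1/4}$, and one centered at $t\leq2R$ has volume $O(R^{19/4})$. So $\sup_x|B_R(x)|$ is comparable to $R^{17/2}$.

\section{Directions}

Our constants come from compactness and from Lemma \ref{lem:towsner}, and we have no explicit bound for them. It would be interesting to know whether the constant in Theorem \ref{thm:box}(a) can be taken polynomial in $1/\epsilon$.

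The structure theory we used has counterparts for RCD spaces \cite{MN,BS,BPS}. We expect Theorem \ref{thm:box} to hold there, with the essential dimension in place of $n$ and with normalized measures, but we have proved it only for manifolds and their limits.

Finally, the side lengths $r_k$ describe typical points, whereas the widths in Perelman's theorem see every point and also depend on topology. Theorem \ref{thm:growth} relates the two only to the extent of deciding which are unbounded. One could ask which further hypotheses make them comparable.

\end{document}
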